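\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bX}{\mathbb{X}}
\newcommand{\bJ}{\mathbb{J}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
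\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\spn}{span}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title{Instability of fully localised gravity-capillary solitary waves on deep water}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The three-dimensional gravity-capillary water-wave problem in infinite depth has two families of small-amplitude \emph{fully localised solitary waves} modelled on the ground state of the cubic Schr\"odinger equation. We prove that both are linearly and nonlinearly unstable. A wave of amplitude of order $\eps$ has a dominant real eigenvalue of order $\eps^{5/2}$, whose coefficient we compute. The eigenvalue is absent from the Schr\"odinger approximation and is produced by the mean flow beneath the wave. It is found by splitting the problem in Fourier space and reducing it to a $2\times2$ determinant.
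\end{abstract}

\section{Introduction}

Consider an infinitely deep perfect fluid in irrotational motion, which occupies the region $\{y<\eta(x,z,t)\}$ and is acted upon by gravity and surface tension. Let $\Phi$ be the trace of the velocity potential $\varphi$ on the surface, write $\nabla=(\partial_x,\partial_z)$, and let $G(\eta)\Phi=(\varphi_y-\nabla\eta\cdot\nabla\varphi)|_{y=\eta}$. In dimensionless variables and a frame moving with speed $c$ in the $x$-direction, the equations of motion are
\begin{align}
\eta_t&=c\eta_x+G(\eta)\Phi,\label{ww1}\\
\Phi_t&=c\Phi_x-\eta+\nabla\cdot\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}-\frac12|\nabla\Phi|^2+\frac{(G(\eta)\Phi+\nabla\eta\cdot\nabla\Phi)^2}{2(1+|\nabla\eta|^2)}\label{ww2}
\end{align}
(Zakharov \cite{Zak}, Craig \& Sulem \cite{CS}). With $U=(\eta,\Phi)$ and $\bJ(f_1,f_2)=(f_2,-f_1)$ they read $U_t=\bJ H'(U)$, where
$$H(U)=\tfrac12\langle\Phi,G(\eta)\Phi\rangle+c\langle\eta_x,\Phi\rangle+\cK(\eta),\qquad \cK(\eta)=\int_{\R^2}\Big(\tfrac12\eta^2+\sqrt{1+|\nabla\eta|^2}-1\Big),$$
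and $\langle\cdot,\cdot\rangle$ is the $L^2$ pairing. We measure $U$ in the spaces
$$\bX^r=H^{r+1}(\R^2)\times\big(\dot H^{1/2}(\R^2)\cap\dot H^{r+1/2}(\R^2)\big),$$
of which $\bX^0$ is the energy space.

A \emph{fully localised solitary wave} is a nontrivial time-independent solution with $\eta\to0$ as $|(x,z)|\to\infty$. For $c^2=2(1-\eps^2)$ and small $\eps>0$, Buffoni, Groves \& Wahl\'en \cite{BGW} constructed a wave of elevation and a wave of depression with
$$\eta(x,z)=\pm\eps\zeta_0(\eps x,\eps z)\cos x+o(\eps).$$
Their profiles are \emph{symmetric}, that is even in $x$ and in $z$, and $\zeta_0$ is the positive, symmetric, decaying solution of
\begin{equation}
(2-\partial_X^2-2\partial_Z^2)\zeta-\tfrac{11}{8}|\zeta|^2\zeta=0.\label{nls}
\end{equation}
Here we decide whether these waves are stable. Let $U_\eps$ be either of them, let $\bL=H''(U_\eps)$, and define the positive numbers
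$$\Gamma=\big\||D|^{-1/2}\partial_X(\zeta_0^2)\big\|_{L^2}^2,\qquad \Theta=\int_{\R^2}\big(X^2+\tfrac12Z^2\big)\zeta_0^2,\qquad\text{where } D=-\ii\nabla.$$

\begin{theorem}\label{thm:lin}
For each sufficiently small $\eps>0$ the linearised operator $\bJ\bL$ on $\bX^0$ has a pair of simple real eigenvalues $\pm\lambda_\eps$, where
$$\lambda_\eps=\Big(\frac{3\Gamma}{4\Theta}\Big)^{1/2}\eps^{5/2}+O(\eps^3).$$
Its spectrum contains at most one other point in the open right half-plane, and such a point is a simple real eigenvalue of size $O(\eps^3)$.
\end{theorem}

\begin{theorem}\label{thm:nonlin}
Fix an integer $s\geq5$ and let $\eps>0$ be sufficiently small. There is a pair $u_0$ of Schwartz functions, and for each $R>0$ there are $\rho,\rho'>0$, with the following property. If $0<\kappa<\rho$ and $t_\kappa=\lambda_\eps^{-1}\log(\rho/\kappa)$, then every solution $U\in C^1([0,t_\kappa];\bX^2)$ of \eqref{ww1}, \eqref{ww2} with $U(0)=U_\eps+\kappa u_0$ and $\sup_t\|U(t)\|_{\bX^s}\leq R$ satisfies
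$$\inf_{a\in\R^2}\|U(t_\kappa)-U_\eps(\cdot+a)\|_{\bX^0}\geq\rho'.$$
In particular, $U_\eps$ is orbitally unstable in $\bX^s$.
\end{theorem}

The last assertion follows by taking $R=\|U_\eps\|_{\bX^s}+1$. The initial-value problem is locally well posed for these data (Alazard, Burq \& Zuily \cite{ABZ}).

The theorems prove a prediction of numerical studies. Akers \& Milewski \cite{AM} and Wang \& Milewski \cite{WM}, using truncations of \eqref{ww1}, \eqref{ww2}, found that the small waves are unstable and that the waves of depression become stable at finite amplitude; see also Akylas \& Cho \cite{AC} for a model equation. We do not treat finite amplitudes, nor do we decide for which wave the second eigenvalue allowed by Theorem \ref{thm:lin} occurs.

A formal argument explains the exponent $5/2$. Envelopes of wave packets evolve on the time scale $\eps^{-2}$ according to the cubic Schr\"odinger equation in the plane. This equation is $L^2$-critical, and its linearisation at $\zeta_0$ has no unstable eigenvalue. It has instead a Jordan chain of length four at the origin. At relative order $\eps$ the energy acquires the nonlocal term $-\frac14\eps\||D|^{-1/2}\partial_X|\zeta|^2\|_{L^2}^2$, which describes the induced mean flow (Dysthe \cite{Dys}, Hogan \cite{Hog}). This term makes the momentum of the wave a decreasing function of $\eps$, and splits off from the chain two eigenvalues of relative size $\eps^{1/2}$. Comech \& Pelinovsky \cite{CP} describe the corresponding degeneracy for standing waves of Schr\"odinger equations.

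The criterion of Grillakis, Shatah \& Strauss \cite{GSS} does not turn this argument into a proof. It requires $\bL$ to have one negative direction and a kernel generated by symmetries. Here a shift of the carrier wave relative to its envelope is almost, but not exactly, a symmetry, and the sign of $\bL$ in that direction is unknown. We therefore construct the eigenvalue directly, in a way which does not depend upon this sign.

Our starting point is the idea of \cite{BGW}: the part of $\eta$ whose Fourier transform is supported away from $(\pm1,0)$ is eliminated, and the remaining equation is treated as a perturbation of \eqref{nls} using the nondegeneracy of $\zeta_0$. The error in the reduced equation of \cite{BGW} is larger than the mean-flow term. In Sections \ref{sec:anal} and \ref{sec:red} we therefore carry out the reduction in a scaled Wiener algebra, where this term is resolved. In Section \ref{sec:der} the same splitting reduces the eigenvalue problem to a $2\times2$ matrix, and in Section \ref{sec:sol} we locate the zeros of its determinant. A theorem of Lin \& Zeng \cite{LZ} shows that no unstable eigenvalue has been missed. Section \ref{sec:nonlin} proves Theorem \ref{thm:nonlin} by a bootstrap argument of the kind used by Guo \& Strauss \cite{GS} and Jin, Liao \& Lin \cite{JLL}, in which conservation of $H$ compensates for the loss of derivatives.

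The earlier rigorous results point to two other types of behaviour. Sets of energy-minimising solitary waves are conditionally stable for two-dimensional flows on deep water (Groves \& Wahl\'en \cite{GW}), and for three-dimensional flows with finite depth and strong surface tension (Buffoni \emph{et al.}\ \cite{BGSW}). Line solitary waves in finite depth are transversely unstable: Rousset \& Tzvetkov \cite{RT} proved nonlinear instability for strong surface tension, and Groves, Sun \& Wahl\'en \cite{GSW} proved linear instability for weak surface tension. To our knowledge, no fully localised solitary water wave has previously been proved unstable.

\section{Analyticity}\label{sec:anal}

In this section we introduce the function spaces and write the eigenvalue problem as a single equation. The integer $s\geq5$ is fixed. Until Section \ref{sec:nonlin}, constants implied by $\lesssim$ and $O(\cdot)$ are independent of $\eps$.

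We write $u(x,z)=\int\hat u(k)\ee^{\ii(k_1x+k_3z)}\,\dd k$, so that $\widehat{uv}=\hat u*\hat v$. For $n\geq0$ let $\cW^n_p$ be the space with norm $|u|_{n,p}=\|\langle k\rangle^n\hat u\|_{L^p}$, where $\langle k\rangle=(1+|k|^2)^{1/2}$. Young's inequality gives $|uv|_{n,p}\lesssim|u|_{n,1}|v|_{n,p}$. Hence
$$\cW^n=\cW_1^n\cap\cW^n_\infty,\qquad |u|_n=|u|_{n,1}+\eps^2|u|_{n,\infty},$$
is an algebra, uniformly in $\eps$. The weight is chosen so that a wave packet of amplitude one and width $\eps^{-1}$ has norm of order one. Furthermore
\begin{equation}
\|u\|_{H^n}\lesssim\eps^{-1}|u|_n,\qquad\|u\|_{\dot H^{-1/2}}\lesssim\eps^{-3/2}|u|_0;\label{emb}
\end{equation}
for the second estimate, split the integral at $|k|=\eps$.

\begin{lemma}\label{lem:anal}
Let $n\geq0$ and $p\in\{1,2,\infty\}$, and let $\eta$ lie in a sufficiently small ball in $\cW_1^{n+1}$. Then $G(\eta)=|D|+O(|\eta|_{1,1})$ is a symmetric isomorphism $\dot H^{1/2}\to\dot H^{-1/2}$, and
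$$G(\eta)^{-1}\xi=|D|^{-1}\xi+M_1(\eta)\xi,\qquad\xi\in L^2\cap\dot H^{-1/2}.$$
Here $M_1$ is a bounded analytic function on this ball, with values in the bounded operators $\cW^n_p\to\cW^{n+1}_p$, and $M_1(0)=0$.
\end{lemma}
\begin{proof}
Put $\sigma=\ee^y\eta$. The map $(x,y,z)\mapsto(x,y+\sigma,z)$ takes $\Sigma=\{y<0\}$ onto the fluid domain and turns the Dirichlet integral into
$$\int_\Sigma\Big((1+\sigma)|\nabla u|^2-2u_y\nabla\sigma\cdot\nabla u+\frac{1+|\nabla\sigma|^2}{1+\sigma}u_y^2\Big)=:\int_\Sigma(I+\Xi)\grad u\cdot\grad u,$$
where $\grad=(\nabla,\partial_y)$. Since $\|\Xi\|_\infty\lesssim|\eta|_{1,1}$, the first assertion follows from Dirichlet's principle.

Let $\Pi$ be the orthogonal projection of $L^2(\Sigma)^3$ onto gradients. The weak form of the Neumann problem shows that $G(\eta)^{-1}\xi=u|_{y=0}$, where
$$(I+\Pi\Xi)\grad u=F_0:=\grad(\ee^{y|D|}|D|^{-1}\xi).$$
For a field $F=(F_\parallel,F_\perp)$ one has $\Pi F=\grad w_F$ with
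$$\hat w_F(k,y)=\int_{-\infty}^0\big(-\ii k\cdot\hat F_\parallel\,\gamma+\hat F_\perp\,\partial_{y'}\gamma\big)\,\dd y',\qquad\gamma=\frac{\ee^{-|k||y-y'|}+\ee^{|k|(y+y')}}{2|k|}.$$
Thus $\Pi$ acts at each $k$ as a constant matrix plus an integral operator with kernel $O(|k|\ee^{-|k||y-y'|})$, and $|\hat w_F(k,0)|\lesssim\int\ee^{|k|y'}|\hat F|\,\dd y'$. In the norm $[F]_p=\|\langle k\rangle^n\sup_y|\hat F(k,y)|\|_{L^p}$ we obtain
$$[\Pi F]_p\lesssim[F]_p,\qquad \big|w_F|_{y=0}\big|_{n+1,p}\lesssim[\ee^{-y}F]_p,\qquad[F_0]_p\lesssim|\xi|_{n,p}.$$
Also $[F\tilde F]_p\lesssim[F]_1[\tilde F]_p$, so that $\ee^{-y}\Xi$ is analytic in $\eta$ with respect to $[\,\cdot\,]_1$; it vanishes at $\eta=0$. We may therefore set $M_1(\eta)\xi=-w_F|_{y=0}$ with $F=\Xi\sum_{j\geq0}(-\Pi\Xi)^jF_0$. For $\xi\in\dot H^{-1/2}$ the sum also converges in $L^2(\Sigma)^3$, and equals $\grad u$.
\end{proof}

For a steady solution $\Phi=-cG(\eta)^{-1}\eta_x$. After this substitution the right-hand side of \eqref{ww2} is $-\cJ_c'(\eta)$, where
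$$\cJ_c(\eta)=\cK(\eta)-c^2\cL(\eta),\qquad\cL(\eta)=\tfrac12\langle\eta_x,G(\eta)^{-1}\eta_x\rangle$$
and the prime denotes the $L^2$-gradient (see \cite[\S1]{BGW}). The next statement follows from Lemma \ref{lem:anal} and its proof, in which only products and operators acting pointwise in $k$ occur.

\begin{corollary}\label{cor:anal}
The map $\cJ_c'\colon\cW^{s+2}\to\cW^s$ is analytic and bounded on a ball about the origin, with radius and bound independent of $\eps$ and of $c$ near $\sqrt2$. Its Taylor coefficients have the following \emph{support property}. As complex multilinear maps, they send functions with compact Fourier supports $\Omega_1,\dots,\Omega_j$ to a function with Fourier support in $\Omega_1+\dots+\Omega_j$.
\end{corollary}

The linear part of $\cJ_c'$ is $g_c(D)$, where
$$g_c(k)=1+|k|^2-c^2f(k)=(1-|k|)^2+\frac{2k_3^2}{|k|}+(2-c^2)f(k),\qquad f(k)=\frac{k_1^2}{|k|}.$$
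Let $m(k)=k_1k/|k|$ and $v=m(D)\eta$. When $\hat\eta$ has compact support, the cubic and quartic parts of $\cJ_c$ are
\begin{align}
\cJ_3(\eta)&=-\frac{c^2}2\int\eta(\eta_x^2-|v|^2),\nonumber\\
\cJ_4(\eta)&=-\frac18\int|\nabla\eta|^4-\frac{c^2}2\int\eta^2v\cdot\nabla\eta_x-\frac{c^2}2\big\||D|^{-1/2}\nabla\cdot(\eta v)\big\|_{L^2}^2.\label{J4}
\end{align}
These formulae follow from the expansion of $G$ in \cite{CS}; their gradients are listed in \cite[Lemma 2.4]{BGW}. The quadratic map $\cJ_3'$ has the locally Lipschitz symbol
$$n_2(k,l)=\tfrac12c^2\big(k_1l_1+m(k)\cdot m(l)-(k_1+l_1)^2+m(k+l)\cdot(m(k)+m(l))\big),$$
and with $e=(1,0)$ we have
\begin{equation}
n_2(e,e)=c^2,\qquad n_2(e,-e)=0.\label{null}
\end{equation}

We now linearise about a symmetric steady solution with $|\eta|_{s+2}\lesssim\eps$. The surface velocities
$$B=\frac{G(\eta)\Phi+\nabla\eta\cdot\nabla\Phi}{1+|\nabla\eta|^2},\qquad V=\nabla\Phi-B\nabla\eta$$
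are $O(\eps)$ in $\cW^{s+1}$. Put $b=ce-V$ and
$$M=G(\eta)^{-1},\quad\cD h=\nabla\cdot(bh),\quad\cD^*=-b\cdot\nabla,\quad\cA=\cK''(\eta)-(b\cdot\nabla B),$$
and define
\begin{equation}
T(\lambda)=\cA+(\lambda+\cD^*)M(\lambda-\cD)=S+\lambda C+\lambda^2M,\label{pencil}
\end{equation}
so that $S=\cA-\cD^*M\cD$ and $C=\cD^*M-M\cD$.

The operators $S$ and $M$ are symmetric and preserve parity in $x$, while $C$ is skew-symmetric and reverses it. All three preserve parity in $z$. Lemma \ref{lem:anal} gives
\begin{equation}
S=g_c(D)+O(\eps)\colon H^1\to H^{-1},\qquad C=-2c\,\partial_x|D|^{-1}+O(\eps)\colon\cW^{s+1}\to\cW^s.\label{SC}
\end{equation}

\begin{proposition}\label{prop:pencil} $ $
\begin{itemize}
\item[(i)] For $u=(h,\xi)\in\bX^0$ one has
$$\langle\bL u,u\rangle=\langle Sh,h\rangle+\langle G(\eta)\tilde\psi,\tilde\psi\rangle,\qquad\tilde\psi=\xi-Bh+M\cD h.$$
\item[(ii)] If $\lambda>0$ and $T(\lambda)h=0$ for some nonzero $h\in\cW^{s+2}$, then $\pm\lambda$ are eigenvalues of $\bJ\bL$.
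\item[(iii)] The identities $S=\dd\cJ_c'[\eta]$ and $C\eta_x=2c\cL'(\eta)$ hold.
\end{itemize}
\end{proposition}
\begin{proof}
We use the shape-derivative formula $\dd G[\eta](h)\Phi=-G(\eta)(Bh)-\nabla\cdot(Vh)$ (Lannes \cite{Lan}; see \cite[\S2]{ABZ} for general depth). If $\eta$, $\Phi$ and $G(\eta)\Phi$ have variations $h$, $\xi$ and $w$, then the last two terms of \eqref{ww2} have variation
\begin{equation}
-V\cdot\nabla\xi+Bw+BV\cdot\nabla h.\label{var}
\end{equation}
In terms of $\psi=\xi-Bh$ the linearised equations are therefore
$$h_t=\cD h+G(\eta)\psi,\qquad\psi_t=-\cA h-\cD^*\psi,$$
and $\langle\bL u,u\rangle=\langle\cA h,h\rangle+2\langle\cD h,\psi\rangle+\langle G(\eta)\psi,\psi\rangle$. Completing the square gives (i).

In (ii) we have $h\in H^1\cap\dot H^{-1/2}$, and $\psi=M(\lambda-\cD)h\in\dot H^{1/2}$ completes $h$ to an eigenvector. Reflection in $x$ conjugates $T(\lambda)$ to $T(-\lambda)$.

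Eliminating $\psi$ from the time-independent linearised equations gives $S=\dd\cJ_c'[\eta]$. Next differentiate $\cJ_c'(\eta)$ with respect to $c$, using \eqref{var} with $h=0$, $w=-\eta_x$ and $\xi=-M\eta_x$. The result is $2c\cL'(\eta)=V\cdot e+\cD^*M\eta_x$. Finally, differentiating $G(\eta)\Phi+c\eta_x=0$ with respect to $x$ yields $V\cdot e=-M\cD\eta_x$.
\end{proof}

\section{Reduction}\label{sec:red}

In this section we reduce the steady problem and determine how its solutions depend upon the speed. We keep the scale $\eps$ fixed and write
$$c^2=2(1-\eps^2\omega)$$
with $\omega$ near $1$. Let $\delta=\frac18$, and let $\chi$ and $\chi_0$ be the characteristic functions of $\{|k-e|<\delta\}\cup\{|k+e|<\delta\}$ and $\{|k|<\delta\}$. We write $\eta_1=\chi(D)\eta$ and $\eta_2=\eta-\eta_1$, and split other functions in the same way.

We have $g_c(k)\gtrsim\langle k\rangle^2$ wherever $\chi(k)=0$. By Corollary \ref{cor:anal} and the contraction principle, the equation $(1-\chi(D))\cJ_c'(\eta_1+\eta_2)=0$ has a unique small solution
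\begin{equation}
\eta_2(\eta_1)=-g_c(D)^{-1}\cJ_3'(\eta_1)+O(|\eta_1|_0^3)\quad\text{in }\cW^{s+2};\label{eta2}
\end{equation}
note that $\chi(D)\cJ_3'(\eta_1)=0$. This solution is analytic in $(\eta_1,c)$ near $(0,\sqrt2)$, with radius and bounds independent of $\eps$. It remains to solve
$$\cF(\eta_1):=\cJ_c'(\eta_1+\eta_2(\eta_1))=g_c(D)\eta_1+\sum_{j\geq2}\cF_j(\eta_1)=0,$$
where $\cF_j$ is homogeneous of degree $j$. The map $\cF$ is the gradient of $\cJ_c(\eta_1+\eta_2(\eta_1))$. Both $\cF$ and $\eta_2$ commute with translations and with the reflections in $x$ and $z$.

There is also an approximate symmetry, generated by $\cH=\ii\sgn(D_1)$.

\begin{lemma}\label{lem:phase}
One has $\cF_2=\cF_4=0$ and $\big|\dd\cF[\eta_1]\cH\eta_1-\cH\cF(\eta_1)\big|_0\lesssim|\eta_1|_0^6$.
\end{lemma}
\begin{proof}
Write $\eta_1=\eta^++\eta^-$, where $\hat\eta^\pm$ is supported near $\pm e$. The maps $\cF_j$ inherit the support property. A term of $\cF_j$ with $j_\pm$ factors $\eta^\pm$ thus has Fourier support within $j\delta$ of $(j_+-j_-)e$. It also lies in the range of $\chi(D)$. For $j\leq5$ we have $(j+1)\delta<1$, so the term vanishes unless $j_+-j_-=\pm1$, and it is then supported near $\pm e$. Hence $\cF_2=\cF_4=0$, while $\cF_3$ and $\cF_5$ commute with $\eta^\pm\mapsto\ee^{\pm\ii\alpha}\eta^\pm$. Differentiating at $\alpha=0$ gives the estimate.
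\end{proof}

To pass to envelopes, let $\cY_j\subseteq H^j$ be the real Banach space of complex-valued functions of $(X,Z)$ with norm
$$\|\zeta\|_{(j)}=\|\langle K\rangle^j\hat\zeta\|_{L^1}+\|\langle K\rangle^j\hat\zeta\|_{L^\infty},$$
and put $(\zeta,\tilde\zeta)=\frac12\re\int\zeta\overline{\tilde\zeta}$. With $\chi_\eps=\chi_0(\eps D)$ define
$$(E\zeta)(x,z)=\re\big((\chi_\eps\zeta)(\eps x,\eps z)\ee^{\ii x}\big).$$
For real $u$ let $Pu$ be the unique function in the range of $\chi_\eps$ with $EPu=\chi(D)u$. Then $|E\zeta|_n$ is comparable to $\|\chi_\eps\zeta\|_{(0)}$ for each $n$, and
$$\langle u,E\zeta\rangle=\eps^{-2}(Pu,\zeta),\qquad\cH E\zeta=E(\ii\zeta).$$
The two reflections act on envelopes as $\zeta\mapsto\overline{\zeta(-X,Z)}$ and $\zeta\mapsto\zeta(X,-Z)$.

With $\eta_1=\eps E\zeta$ and $\zeta=\chi_\eps\zeta$ the reduced equation becomes
\begin{equation}
A_\eps\zeta+N_\eps(\zeta)=0,\qquad A_\eps=\eps^{-2}g_c(e+\eps D),\quad N_\eps(\zeta)=\eps^{-3}P\sum_{j\geq3}\cF_j(\eps E\zeta).\label{red}
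\end{equation}
Its left-hand side is the gradient, with respect to $(\cdot,\cdot)$, of
$$\tilde\cJ(\zeta)=\eps^{-2}\cJ_c(\eta_1+\eta_2(\eta_1))=\tfrac12(A_\eps\zeta,\zeta)+\int_0^1(N_\eps(\tau\zeta),\zeta)\,\dd\tau.$$
Because $\cF_4=0$, the terms of $N_\eps$ beyond the cubic one are $O(\eps^2)$ in $\cY_0$, together with their derivatives, on bounded sets. The mean flow appears in the quartic part $\tilde\cJ_4$ of $\tilde\cJ$.

\begin{lemma}\label{lem:quartic}
For $\zeta=\chi_\eps\zeta$ one has
$$\tilde\cJ_4(\zeta)=(2\pi)^2\int n_4(\eps K^1,\dots,\eps K^4)\,\hat\zeta(K^1)\hat\zeta(K^2)\overline{\hat\zeta(K^3)\hat\zeta(K^4)}\,\dd K^1\dd K^2\dd K^3,$$
where $K^4=K^1+K^2-K^3$. The symmetrised kernel $n_4$ is real and satisfies
$$n_4(p)=-\tfrac{11}{64}+n_{\rm lin}(p)-\tfrac18\big(f(p^1-p^3)+f(p^1-p^4)\big)+O(|p|^2+\eps^2)$$
for a fixed linear function $n_{\rm lin}$ of $p=(p^1,\dots,p^4)$.
\end{lemma}
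\begin{proof}
By \eqref{eta2},
$$\eps^2\tilde\cJ_4(\zeta)=\cJ_4(\eta_1)-\tfrac12\langle\cJ_3'(\eta_1),g_c(D)^{-1}\cJ_3'(\eta_1)\rangle.$$
Only terms with two factors $\eta^+$ and two factors $\eta^-$ contribute, and all the symbols are real. This gives the stated form, normalised so that $n_4=1$ corresponds to $\int|\zeta|^4$.

Each of $\eta_1v$ and $\cJ_3'(\eta_1)$ is the orthogonal sum of a second harmonic, with Fourier support near $\pm2e$, and a mean part, with Fourier support near $0$. The first two terms in \eqref{J4} and the two second-harmonic contributions have kernels which are smooth in $p$ and $c$. Their values at $p=0$, $c^2=2$ are found by inserting $\eta_1=\cos x$ and averaging. In that case $v=e\cos x$ and $\cJ_3'(\eta_1)=\cos2x$, while $g_c(2e)=1$. The four values add up to
$$-\tfrac3{64}+\tfrac38-\tfrac14-\tfrac14=-\tfrac{11}{64}.$$

By \eqref{null} the mean part of $\cJ_3'(\eta_1)$ has symbol $O(|p|)$, so it contributes $O(|p|^2)$. The mean part of $\eta_1v$ is bilinear in $(\zeta,\bar\zeta)$ with symbol
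$$\tfrac14\eps^2\big(m(e+p^1)+m(e+p^3)\big)=\tfrac12\eps^2\big(e+O(|p|)\big).$$
In \eqref{J4} it is paired with itself through the matrix $k\otimes k/|k|$ at $k=p^1-p^3$. It therefore contributes $-\frac18c^2f(p^1-p^3)+O(|p|^2)$, and symmetrisation completes the proof.
\end{proof}

Put $A_0=2\omega-\partial_X^2-2\partial_Z^2$ and $N_0(\zeta)=-\frac{11}8|\zeta|^2\zeta$. For $|K|<\delta/\eps$ the symbol of $A_\eps$ is comparable to $\langle K\rangle^2$, and Taylor's theorem gives
\begin{equation}
A_\eps(K)=A_0(K)+\eps A_{\rm odd}(K)+O(\eps^2\langle K\rangle^4),\label{Aeps}
\end{equation}
where $A_{\rm odd}$ is an odd cubic polynomial.

\begin{corollary}\label{cor:approx}
One has $\chi_\eps A_\eps^{-1}=A_0^{-1}+O(\eps)$ as operators $\cY_0\to\cY_1$. As maps from bounded subsets of $\cY_1$ to $\cY_0$, one has $N_\eps=N_0+O(\eps)$ in the $C^1$ norm.
\end{corollary}
\begin{proof}
The symbols in the first assertion differ by $O(\eps\langle K\rangle^{-1})$. This follows from \eqref{Aeps} when $|K|<\delta/\eps$ and is evident otherwise. The cubic part of $N_\eps$ is a convolution operator with kernel $8n_4\prod_{j=1}^4\chi_0(\eps K^j)$, which differs from $-\frac{11}8$ by $O(\eps\sum_{j=1}^3\langle K^j\rangle)$. Young's inequality gives the second assertion.
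\end{proof}

Let $Q$ denote either $\zeta_0$ or $-\zeta_0$. Then $Q_\omega=\omega^{1/2}Q(\omega^{1/2}\,\cdot)$ solves $A_0\zeta+N_0(\zeta)=0$. At $\omega=1$ the linearisation is
$$L_0\zeta=L_+\re\zeta+\ii L_-\im\zeta,\qquad L_+=A_0-\tfrac{33}8Q^2,\quad L_-=A_0-\tfrac{11}8Q^2.$$
We use the following classical facts (Weinstein \cite{Wei}, Kwong \cite{Kwo}, Chang \emph{et al.}\ \cite{CGNT}). The function $Q$ is Schwartz. The self-adjoint operator $L_0$ has essential spectrum $[2,\infty)$ and exactly one negative eigenvalue, which is simple; we call its eigenfunction $q_0$. The kernel of $L_0$ is spanned by
$$q_1=\ii Q,\qquad q_2=Q_X,\qquad q_3=Q_Z.$$
We write $\cR_0$ for the operator which vanishes on this kernel and inverts $L_0$ on its orthogonal complement.

It follows that
\begin{equation}
(\zeta,a)\mapsto\Big(\zeta+A_0^{-1}\Big(\dd N_0[Q]\zeta-\sum_{j=1}^3a_jq_j\Big),\ \big((\zeta,q_j)\big)_{j=1}^3\Big)\label{border}
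\end{equation}
is an isomorphism of $\cY_1\times\R^3$. Indeed it is an isomorphism of $H^1\times\R^3$ by the Fredholm alternative. If the first component of the image lies in $\cY_1$, then $\zeta\in\cY_1+H^2$ and so $\hat\zeta\in L^1$. Hence $\dd N_0[Q]\zeta\in\cY_0$ and $\zeta\in\cY_1$.

\begin{proposition}\label{prop:waves}
There is $\omega_0>0$ such that, for $|\omega-1|\leq\omega_0$ and small $\eps$, equation \eqref{red} has a solution $\zeta_{\eps,\omega}$ which is invariant under both reflections and satisfies
$$\|\zeta_{\eps,\omega}-Q_\omega\|_{(1)}\lesssim\eps,\qquad\|\zeta_{\eps,\omega}\|_{(2)}\lesssim1,\qquad\|\partial_\omega^n\zeta_{\eps,\omega}\|_{(1)}\lesssim1\quad(n\leq8).$$
\end{proposition}
\begin{proof}
Write \eqref{red} as $\zeta+\chi_\eps A_\eps^{-1}N_\eps(\zeta)=0$ in the invariant subspace of $\cY_1$; every solution satisfies $\zeta=\chi_\eps\zeta$. The derivatives of each order of the left-hand side with respect to $(\zeta,\omega)$ are bounded uniformly in $\eps$. By Corollary \ref{cor:approx} it is $O(\eps)$-close in $C^1$ to $\zeta+A_0^{-1}N_0(\zeta)$.

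Each of $q_1,q_2,q_3$ is odd under one of the reflections. The invertibility of \eqref{border} therefore shows that the limiting map has an invertible derivative at $Q_\omega$ on the invariant subspace, for $\omega$ near $1$. The contraction principle gives the solution and the first estimate. The second follows from the equation, and the third by implicit differentiation.
\end{proof}

\begin{remark}
For $\omega=1$ these are the waves of \cite{BGW}. By \eqref{emb} and \eqref{eta2}, the envelope is $O(\eps)$-close to $Q$ in $H^1$, and $\eta_2$ is $O(\eps^2)$-close to its quadratic part in $H^3$. They thus lie in the sets in which \cite[Theorems 3.9 and 5.3]{BGW} give uniqueness.
\end{remark}

\begin{proposition}\label{prop:slope}
Along the family of waves given by Proposition \ref{prop:waves}, one has at $\omega=1$
$$2c\,\eps^2\frac{\dd}{\dd c}\cL(\eta)=\tfrac38\Gamma\eps+O(\eps^{3/2}).$$
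\end{proposition}
\begin{proof}
Let $j(\omega)=\tilde\cJ(\zeta_{\eps,\omega})$. The derivatives of $\tilde\cJ$ with respect to $(\zeta,\omega)$ are uniformly bounded on bounded subsets of $\chi_\eps\cY_1$, so that $j^{(8)}=O(1)$. Since $\zeta_{\eps,\omega}$ is a critical point, $j(\omega)=\tilde\cJ(\chi_\eps Q_\omega)+O(\eps^2)$.

We evaluate this expression using \eqref{Aeps} and Lemma \ref{lem:quartic}. The function $\hat Q_\omega$ is even and rapidly decreasing. Hence $A_{\rm odd}$ and $n_{\rm lin}$ contribute nothing, and the cut-off may be removed with error $O(\eps^2)$. By scaling,
$$j(\omega)=j_0\omega-\tfrac14\Gamma\eps\omega^{3/2}+r(\omega),\qquad r=O(\eps^2),\quad r^{(8)}=O(1),$$
where $j_0$ is a constant. The interpolation inequality $|r''(1)|\lesssim\tau^{-2}\sup|r|+\tau^6\sup|r^{(8)}|$ with $\tau=\eps^{1/4}$ gives
$$j''(1)=-\tfrac3{16}\Gamma\eps+O(\eps^{3/2}).$$
Finally $j'=2\cL(\eta)$ by criticality, and $\dd\omega/\dd c=-c\eps^{-2}$. The quantity in question is therefore $-c^2j''(1)$.
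\end{proof}

\section{Derivation of the reduced eigenvalue problem}\label{sec:der}

From now on $\omega=1$, $\zeta_\eps=\zeta_{\eps,1}$, and $\eta$ is the corresponding wave, so that $|\eta_1|_{s+2}\lesssim\eps$ and $|\eta_2|_{s+2}\lesssim\eps^2$. We study \eqref{pencil} using the spaces $\cX=\cW^{s+2}$ and $\cZ=\cW^s$ of real functions, with the norms
$$\|h\|_\cX=\|Ph\|_{(1)}+\eps^{-1}|h_2|_{s+2},\qquad\|w\|_\cZ=\eps^{-2}\|Pw\|_{(0)}+\eps^{-1}|w_2|_s.$$
The estimates \eqref{emb}, applied separately to the two parts of each function, give
\begin{equation}
|\langle w,h\rangle|\lesssim\|w\|_\cZ\|h\|_\cX,\qquad|\langle Mh,\tilde h\rangle|\lesssim\eps^{-2}\|h\|_\cX\|\tilde h\|_\cX.\label{pair}
\end{equation}

Write $S=\dd\cJ_c'[\eta]$ in blocks $S_{ij}$ according to the splitting $h=h_1+h_2$. In the norms $|\cdot|_{s+2}$ and $|\cdot|_s$ we have $S_{12},S_{21}=O(\eps)$ and $S_{22}^{-1}=O(1)$. Define
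$$\cI h_1=h_1+\dd\eta_2[\eta_1]h_1=h_1-S_{22}^{-1}S_{21}h_1.$$
Then
\begin{equation}
S\cI=\dd\cF[\eta_1],\qquad\eps^{-2}P\,\dd\cF[\eta_1]E=\chi_\eps A_\eps+\dd N_\eps[\zeta_\eps].\label{schur}
\end{equation}
Finally set
$$p_j=\eps^2Eq_j,\qquad\cP=\spn\{p_1,p_2,p_3\},\qquad\tilde C=\eps^2C,\qquad C_0=-2\sqrt2\,\ii,$$
and note that $\langle p_j,h\rangle=(Ph,q_j)$.

\begin{lemma}\label{lem:inverse}
For each $w\in\cZ$ there is a unique $\cR w\in\cX$ with $\cR w\perp\cP$ and $S\cR w-w\in\cP$, and
$$\|\cR w\|_\cX+\|S\cR w\|_\cZ\lesssim\|w\|_\cZ.$$
The operator $\cR$ commutes with both reflections. Moreover $\|\tilde Ch\|_\cZ\lesssim\|h\|_\cX$ and
\begin{align}
\|P\cR\tilde Ch-\cR_0C_0Ph\|_{(1)}&\lesssim\eps\|h\|_\cX,\label{app1}\\
|\langle\tilde Ch,\tilde h\rangle-(C_0Ph,P\tilde h)|&\lesssim\eps\|h\|_\cX\|\tilde h\|_\cX.\label{app2}
\end{align}
\end{lemma}
\begin{proof}
Put $\zeta=Ph$. By \eqref{schur}, the problem $Sh=w+\sum a_jp_j$, $h\perp\cP$ is equivalent to $h_2=S_{22}^{-1}(w_2-S_{21}h_1)$ together with
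$$\zeta+\chi_\eps A_\eps^{-1}\Big(\dd N_\eps[\zeta_\eps]\zeta-\sum a_jq_j\Big)=\chi_\eps A_\eps^{-1}\tilde w,\qquad(\zeta,q_j)=0\quad(j=1,2,3).$$
Here $\tilde w=\eps^{-2}P(w_1-S_{12}S_{22}^{-1}w_2)$ satisfies $\|\tilde w\|_{(0)}\lesssim\|w\|_\cZ$. The operator on the left is an $O(\eps)$ perturbation of \eqref{border}. This proves existence, uniqueness and the bound, and shows that $\zeta=\cR_0\tilde w+O(\eps\|w\|_\cZ)$ in $\cY_1$. Uniqueness implies the statement about reflections.

By \eqref{SC},
$$\|PCh-C_0Ph\|_{(0)}+|(Ch)_2|_s\lesssim\eps\|h\|_\cX.$$
This gives the bound for $\tilde C$ and \eqref{app2}. For $w=\tilde Ch$ it gives $\tilde w=C_0Ph+O(\eps\|h\|_\cX)$, and hence \eqref{app1}.
\end{proof}

Translations account for only two of the three directions in the kernel of $L_0$. Lemma \ref{lem:phase} shows that $S$ is very small in the third.

\begin{lemma}\label{lem:kernel}
There are $\phi_1=\eps^{-1}\eta_x$, $\phi_2$ and $\phi_3=\eps^{-2}\eta_z$ in $\cX$ with
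$$\|\phi_j\|_\cX\lesssim1,\qquad\|P\phi_j-q_j\|_{(0)}\lesssim\eps,\qquad S\phi_1=S\phi_3=0,\qquad S\phi_2\in\cP,$$
and $\mu:=\langle S\phi_2,\phi_2\rangle=O(\eps^2)$. Both $\phi_1$ and $\phi_2$ are odd in $x$ and even in $z$.
\end{lemma}
\begin{proof}
Translation invariance gives $\eta_x=\cI\eta_{1x}$, $\eta_z=\cI\eta_{1z}$ and $S\eta_x=S\eta_z=0$. Put $\phi=\eps^{-2}\cI(\eta_{1x}-\cH\eta_1)$. Then
$$P\phi_1=\ii\zeta_\eps+\eps\partial_X\zeta_\eps,\qquad P\phi=\partial_X\zeta_\eps,\qquad P\phi_3=\partial_Z\zeta_\eps,$$
so Proposition \ref{prop:waves} gives the required estimates for $\phi_1$, $\phi$ and $\phi_3$. Since $\cF(\eta_1)=0$, Lemma \ref{lem:phase} shows that $S\phi=-\eps^{-2}\dd\cF[\eta_1]\cH\eta_1$ is $O(\eps^4)$ in $\cW^s$, and hence $O(\eps^2)$ in $\cZ$. Take $\phi_2=\phi-\cR S\phi$ and use \eqref{pair}.
\end{proof}

The entries of the reduced matrix will involve the numbers
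$$\alpha_{ij}=-\langle\tilde C\cR\tilde C\phi_i,\phi_j\rangle,\qquad\beta_{ij}=-\langle\tilde C(\cR\tilde C)^3\phi_i,\phi_j\rangle,\qquad i,j\in\{1,2\},$$
all of which are $O(1)$.

\begin{lemma}\label{lem:coeff}
One has $\alpha_{12},\alpha_{21}=O(\eps)$ and
$$\alpha_{11}=\tfrac38\Gamma\eps+O(\eps^{3/2}),\qquad\alpha_{22}=\|\zeta_0\|_{L^2}^2+O(\eps),\qquad\beta_{11}=-\tfrac12\Theta+O(\eps).$$
\end{lemma}
\begin{proof}
Differentiating $\cJ_c'(\eta)=0$ along the family of waves gives $S\partial_c\eta=2c\cL'(\eta)=C\eta_x$. The function $\partial_c\eta$ is symmetric and thus orthogonal to $\cP$, so that $\cR\tilde C\phi_1=\eps\partial_c\eta$. Since $C$ is skew-symmetric,
$$\alpha_{11}=\eps^2\langle\partial_c\eta,C\eta_x\rangle=2c\,\eps^2\frac{\dd}{\dd c}\cL(\eta),$$
and Proposition \ref{prop:slope} applies.

By \eqref{app1} and \eqref{app2}, the other coefficients change by $O(\eps)$ when $\tilde C$, $\cR$, $\phi_j$ and $\langle\cdot,\cdot\rangle$ are replaced by $C_0$, $\cR_0$, $q_j$ and $(\cdot,\cdot)$. Put $\tilde Q=Q+XQ_X+ZQ_Z$ and $\varrho=X^2+\frac12Z^2$. Direct calculation gives
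$$L_+\tilde Q=-4Q,\qquad L_-(\varrho Q)=-4\tilde Q,\qquad L_-(XQ)=-2Q_X,$$
together with $\int Q\tilde Q=0$ and $\int\varrho Q\tilde Q=-\Theta$.

The operator $W=C_0\cR_0C_0$ is symmetric, and $Wq_1=2\ii\tilde Q$ is orthogonal to $q_1,q_2,q_3$. The limits of $\alpha_{12}$ and $\alpha_{21}$ therefore vanish. Those of $\alpha_{22}$ and $\beta_{11}$ are
$$-(Wq_2,q_2)=8(-\tfrac12XQ,Q_X)=\int Q^2,\qquad-(\cR_0Wq_1,Wq_1)=(\varrho Q,\tilde Q)=-\tfrac12\Theta.\qedhere$$
\end{proof}

We can now perform the reduction. The operator $M$ contains $|D|^{-1}$, so $\lambda^2M$ is not a bounded perturbation of $S$. However, its singular part has a favourable sign for real $\lambda$, and by \eqref{null} long waves are only weakly forced.

\begin{lemma}\label{lem:matrix}
Fix $\tau_1>0$, and let $\lambda=\eps^2\Lambda$ with $0<\Lambda\leq(\tau_1\eps)^{1/2}$. For small $\eps$ there is a real $2\times2$ matrix $d(\Lambda)$, continuous in $\Lambda$, such that $T(\lambda)$ has a nontrivial kernel in $\cX$ whenever $\det d(\Lambda)=0$. Its entries satisfy
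\begin{align*}
d_{11}&=\Lambda^2\big(\tfrac38\Gamma\eps-\tfrac12\Theta\Lambda^2+O(\eps^{3/2})\big),\qquad d_{12},\,d_{21}=O(\eps\Lambda^2),\\
d_{22}&=\mu+\Lambda^2\big(\|\zeta_0\|_{L^2}^2+O(\eps)\big).
\end{align*}
\end{lemma}
\begin{proof}
We first remove the singularity. The symbol
$$\theta(k)=\frac{\lambda^2\chi_0(k)}{|k|g_c(k)+\lambda^2}$$
takes values in $[0,1)$ for $k\neq0$, depends continuously upon $\lambda>0$ in the supremum norm, and satisfies $(1-\theta)(g_c+\lambda^2\chi_0/|k|)=g_c$. Hence $(1-\theta(D))T(\lambda)=S+\cV$, where
$$\cV=(1-\theta(D))\Big(\Lambda\tilde C+\lambda^2M_1(\eta)+\lambda^2(1-\chi_0(D))|D|^{-1}\Big)-\theta(D)(S-g_c(D)).$$
The first term is $O(\Lambda)$ as an operator $\cX\to\cZ$. For the second, note that
$$(S-g_c(D))h=\dd\cJ_3'[\eta_1]h_1+O(\eps^2\|h\|_\cX)\quad\text{in }\cW^s.$$
Only frequencies $k$ near $\pm e$ and $l$ near $\mp e$ contribute to $\chi_0(D)\dd\cJ_3'[\eta_1]h_1$. For these, $|n_2(k,l)|\lesssim|k\mp e|+|l\pm e|$ by \eqref{null}, so this function is $O(\eps^2\|\zeta_\eps\|_{(1)}\|Ph\|_{(1)})$ in $\cW^s$. Altogether $\cV=O(\Lambda+\eps)\colon\cX\to\cZ$.

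For $j=1,2$ the function $h^j=(I+\cR\cV)^{-1}\phi_j$ is therefore bounded in $\cX$ and continuous in $\Lambda$. It satisfies $h^j-\phi_j\perp\cP$ and $(S+\cV)h^j\in\cP$. Since $\theta$ vanishes on the support of $\chi$ and $h^j$ is even in $z$, we conclude that
$$T(\lambda)h^j\in\spn\{p_1,p_2\}.$$
Define $d_{ij}=\langle\phi_i,T(\lambda)h^j\rangle$. The matrix with entries $\langle\phi_i,p_j\rangle=(q_i,q_j)+O(\eps)$ is invertible. Thus $h^1$ and $h^2$ are linearly independent, and $T(\lambda)$ annihilates a nontrivial combination of them if $\det d=0$.

To compute $d_{ij}$, put $u^i=(I-\Lambda\cR\tilde C)^{-1}\phi_i$. Then $u^i-\phi_i\perp\cP$ and $(S-\Lambda\tilde C)u^i\in\cP$. Using these relations, their counterparts for $h^j$, and $S\phi_j\in\cP$, we find that
\begin{align*}
d_{ij}=\langle u^i,T(\lambda)h^j\rangle&=\langle(S-\Lambda\tilde C)u^i,\phi_j\rangle+\lambda^2\langle u^i,Mh^j\rangle\\
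&=\langle\phi_i,S\phi_j\rangle-\sum_{n\geq0}\Lambda^{n+1}\langle\tilde C(\cR\tilde C)^n\phi_i,\phi_j\rangle+O(\eps^2\Lambda^2),
\end{align*}
where the remainder is estimated by \eqref{pair}. The terms with even $n$ vanish because $\tilde C$ reverses parity in $x$. Hence
$$d_{ij}=\langle\phi_i,S\phi_j\rangle+\alpha_{ij}\Lambda^2+\beta_{ij}\Lambda^4+O(\Lambda^6+\eps^2\Lambda^2),$$
and Lemmata \ref{lem:kernel} and \ref{lem:coeff} complete the proof.
\end{proof}

\section{Solution of the reduced eigenvalue problem}\label{sec:sol}

In this section we prove Theorem \ref{thm:lin}. We begin with the existence of eigenvalues.

\begin{proposition}\label{prop:roots}
The operator $\bJ\bL$ has eigenvalues $\pm\lambda_\eps$ with the expansion stated in Theorem \ref{thm:lin}. If $\mu<0$ it also has eigenvalues $\pm\lambda_\eps'$ with $0<\lambda_\eps'\lesssim\eps^3$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:matrix} and Proposition \ref{prop:pencil}(ii) it suffices to find zeros of $\det d$. Put $\Lambda^2=\eps\tau$, with $\tau$ in a fixed compact subinterval of $(0,\infty)$ whose interior contains $3\Gamma/(4\Theta)$. Since $\mu=O(\eps^2)$,
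$$\det d=\eps^3\tau^2\|\zeta_0\|_{L^2}^2\big(\tfrac38\Gamma-\tfrac12\Theta\tau+O(\eps^{1/2})\big).$$
The intermediate-value theorem gives a zero with $\tau=3\Gamma/(4\Theta)+O(\eps^{1/2})$.

If $\mu<0$, then $\det d<0$ for all sufficiently small $\Lambda>0$. On the other hand $\det d>0$ at $\Lambda=\tau_2\eps$, provided that the constant $\tau_2$ is large and $\eps$ is small. This gives the second zero.
\end{proof}

Next we count the negative directions of the energy.

\begin{lemma}\label{lem:morse}
There is a constant $b_0$ such that
\begin{equation}
\langle\bL u,u\rangle+b_0\sum_{j=0}^3\langle p_j,h\rangle^2\gtrsim\eps^2\|u\|_{\bX^0}^2,\qquad u=(h,\xi)\in\bX^0.\label{coercive}
\end{equation}
The Morse index of $\bL$ is at most one if $\mu\geq0$ and at most two if $\mu<0$.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:pencil}(i) and the density of $\cX$ in $H^1$, it suffices to prove the corresponding statements for $\langle Sh,h\rangle$ with $h\in\cX$.

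Write $h=\cI h_1+r$, where $\chi(D)r=0$, and put $\zeta=Ph$. By \eqref{schur},
$$\langle Sh,h\rangle=\big((A_\eps+\dd N_\eps[\zeta_\eps])\zeta,\zeta\big)+\langle Sr,r\rangle.$$
By \eqref{SC}, $S$ is uniformly coercive in $H^1$ on the kernel of $\chi(D)$. Thus $\langle Sr,r\rangle\gtrsim\|r\|_{H^1}^2$. The function $\tilde r=\cI h_1-h_1$ satisfies $\langle S\tilde r,\tilde r\rangle=-\langle Sh_1,\tilde r\rangle$, so that also $\|\cI h_1\|_{H^1}\lesssim\|h_1\|_{H^1}\lesssim\eps^{-1}\|\zeta\|_{L^2}$.

To treat the first term, put $a_\eps=\chi_\eps A_\eps^{-1/2}$, $a_0=A_0^{-1/2}$ and
$$Y_\eps=a_\eps\,\dd N_\eps[\zeta_\eps]\,a_\eps,\qquad Y_0=a_0\,\dd N_0[Q]\,a_0.$$
The symbols of $a_\eps$ and $a_0$ are $O(\langle K\rangle^{-1})$ and differ by $O(\eps)$. By Corollary \ref{cor:approx}, the symmetric operator $Y=Y_\eps-Y_0$ is $O(\eps)$ on $\cY_0$. It is then also $O(\eps)$ in the $L^2$ norm, by an argument of Krein and Lax \cite{Lax}: if $\nu\in\cY_0$ and $\|\nu\|_{L^2}=1$, then $\|Y\nu\|_{L^2}^{2^n}\leq\|Y^{2^n}\nu\|_{L^2}\lesssim\|Y\|_{\cY_0\to\cY_0}^{2^n}\|\nu\|_{(0)}$ for every $n$.

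The spectral properties of $L_0$ give, for large $b_0$,
$$((I+Y_0)\nu,\nu)+b_0\sum_{j=0}^3(a_0\nu,q_j)^2\gtrsim\|\nu\|_{L^2}^2.$$
The same inequality thus holds with $Y_\eps$ and $a_\eps$. Taking $\nu=A_\eps^{1/2}\zeta$ proves \eqref{coercive}.

Finally, $\cX=\spn\{\phi_1,\phi_2,\phi_3\}\oplus\cP^\perp$, and this sum is $S$-orthogonal because $S\phi_j\in\cP$. On the first summand $S$ has the matrix $\operatorname{diag}(0,\mu,0)$. On the second it is nonnegative under the single constraint $\langle p_0,h\rangle=0$.
\end{proof}

We combine this count with the following result.

\begin{theorem}[{Lin \& Zeng \cite[Theorem 2.2]{LZ}}]\label{thm:LZ}
Let $\bX$ be a real Hilbert space, let $\bJ\colon\operatorname{dom}\bJ\subseteq\bX^*\to\bX$ satisfy $\bJ^*=-\bJ$, and let $\bL\colon\bX\to\bX^*$ be bounded and symmetric. Suppose that $\bX=\bX_-\oplus\ker\bL\oplus\bX_+$, where the first two summands are finite dimensional, $\bL$ is negative definite on $\bX_-$, and $\bL$ is uniformly positive on the closed subspace $\bX_+$.

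Then $\bJ\bL$ generates a strongly continuous group, and there is an invariant decomposition $\bX=\bX_{\rm u}\oplus\bX_{\rm c}\oplus\bX_{\rm s}$ with $\dim\bX_{\rm u}=\dim\bX_{\rm s}\leq\dim\bX_-$. The group decays exponentially on $\bX_{\rm s}$ as $t\to\infty$ and on $\bX_{\rm u}$ as $t\to-\infty$, and it grows at most polynomially on $\bX_{\rm c}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:lin}]
Take $\bX=\bX^0$ and give $\bJ$ its maximal domain. When $\bX^0$ and its dual are identified with $L^2\times L^2$, the operator $\bJ$ becomes a constant skew-symmetric matrix times the multiplier $\langle k\rangle|k|^{1/2}$. Hence $\bJ^*=-\bJ$. By \eqref{coercive}, $\bL$ is a finite-rank perturbation of a uniformly positive operator, so the spectral theorem provides the required decomposition.

Theorem \ref{thm:LZ} shows that the spectrum in each of the open right and left half-planes consists of eigenvalues, with total multiplicity at most the Morse index of $\bL$. The eigenvalues found in Proposition \ref{prop:roots} already attain the bound in Lemma \ref{lem:morse}, whatever the sign of $\mu$. They are therefore simple, and there are no others.
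\end{proof}

The proof also shows that, for fixed $\eps$,
\begin{equation}
\sup_{t\in\R}\ \ee^{-\lambda_\eps|t|}\,\|\ee^{t\bJ\bL}\|_{\bX^0\to\bX^0}<\infty.\label{group}
\end{equation}

\section{Nonlinear instability}\label{sec:nonlin}

In this section we prove Theorem \ref{thm:nonlin}. Constants may now depend upon $\eps$ and $R$, but not upon $\kappa$, $\rho$ or $t$. We write $\lambda=\lambda_\eps$, and denote the norms of $\bX^0$ and its dual $H^{-1}\times\dot H^{-1/2}$ by $\|\cdot\|$ and $\|\cdot\|_*$. Note that $U_\eps\in H^{s+2}\times H^{s+2}\subseteq\bX^s$.

\begin{lemma}\label{lem:rem}
Put $\alpha=1-4/s>0$. If $\|U_\eps+u\|_{\bX^s}\leq R$ and $\|u\|$ is sufficiently small, then $H'(U_\eps+u)=\bL u+F(u)$, where
$$\|F(u)\|_*\lesssim\|u\|^{1+\alpha},\qquad\big|H(U_\eps+u)-H(U_\eps)-\tfrac12\langle\bL u,u\rangle\big|\lesssim\|u\|^{2+\alpha}.$$
\end{lemma}
\begin{proof}
Since $H^3\subseteq\cW_1^{3/2}$, Lemma \ref{lem:anal} applies with $n=\frac12$ and $p=2$ near $U_\eps$ in $\bX^2$. It shows that
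$$G(\eta)\Phi=(I+|D|M_1(\eta))^{-1}|D|\Phi=|D|\big(\Phi-M_1(\eta)G(\eta)\Phi\big)$$
is a smooth function of $(\eta,\Phi)$ with values in $H^{1/2}\cap\dot H^{-1/2}$. Because $H^{1/2}\subseteq L^4$, the right-hand side of \eqref{ww2} is smooth with values in $L^2$. Thus $H'$ is smooth near $U_\eps$ as a map from $\bX^2$ to the dual of $\bX^0$.

Taylor's theorem bounds the two remainders by multiples of $\|u\|_{\bX^2}^2$ and $\|u\|_{\bX^2}^2\|u\|$. It remains to use the interpolation inequality $\|u\|_{\bX^2}\lesssim\|u\|^{1-2/s}\|u\|_{\bX^s}^{2/s}$.
\end{proof}

Let $v_-$ be a real eigenvector of $\bJ\bL$ with eigenvalue $-\lambda$, and put $\ell_*=\bL v_-$. This is a nonzero element of $\operatorname{dom}\bJ$. It annihilates $\partial_xU_\eps$ and $\partial_zU_\eps$, since these lie in $\ker\bL$. Choose a pair $u_0$ of Schwartz functions with $\langle\ell_*,u_0\rangle=1$. Let $U=U_\eps+u$ be a solution as in Theorem \ref{thm:nonlin}, so that $u_t=\bJ(\bL u+F(u))$.

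We first derive a weak form of Duhamel's formula. For $\ell\in\operatorname{dom}\bJ$ put
$$v(t)=\ee^{-t\bJ\bL}\bJ\ell,\qquad\ell(t)=\ell-\bL\int_0^tv(\tau)\,\dd\tau.$$
Since $\bJ\bL\int_0^tv=v(0)-v(t)$, we have $\bJ\ell(t)=v(t)$. By \eqref{group}, $\|v(t)\|+\|\ell(t)\|_*\lesssim\ee^{\lambda t}$ for $t\geq0$. The derivative of $\langle\ell(t-\tau),u(\tau)\rangle$ with respect to $\tau$ is $-\langle F(u(\tau)),v(t-\tau)\rangle$. As long as $\|u\|$ remains small, Lemma \ref{lem:rem} therefore gives
\begin{equation}
\big|\langle\ell,u(t)\rangle-\kappa\langle\ell(t),u_0\rangle\big|\lesssim\int_0^t\ee^{\lambda(t-\tau)}\|u(\tau)\|^{1+\alpha}\,\dd\tau.\label{duhamel}
\end{equation}

The functionals $\ell_j=(p_j,0)$, $j=0,\dots,3$, belong to $\operatorname{dom}\bJ$. Also $H$ is conserved, because $\langle H',\bJ H'\rangle=0$. Lemma \ref{lem:rem} and \eqref{coercive} thus show that
$$\|u(t)\|\lesssim\kappa+\sum_{j=0}^3|\langle\ell_j,u(t)\rangle|$$
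while $\|u\|$ is small. Inserting \eqref{duhamel}, we obtain a constant $b_1$ with
$$\|u(t)\|\leq b_1\kappa\ee^{\lambda t}+b_1\int_0^t\ee^{\lambda(t-\tau)}\|u(\tau)\|^{1+\alpha}\,\dd\tau.$$
If $\|u(\tau)\|\leq2b_1\kappa\ee^{\lambda\tau}$ for $\tau\leq t\leq t_\kappa$, the integral is $O(\rho^\alpha\kappa\ee^{\lambda t})$. For small $\rho$, a continuity argument therefore shows that $\|u(t)\|\leq2b_1\kappa\ee^{\lambda t}$ throughout $[0,t_\kappa]$.

Now apply \eqref{duhamel} to $\ell_*$, for which $\ell_*(t)=\ee^{\lambda t}\ell_*$. We find that
$$\|u(t_\kappa)\|\lesssim\rho,\qquad\langle\ell_*,u(t_\kappa)\rangle=\rho+O(\rho^{1+\alpha}).$$

It remains to show that this displacement is not a translation. Let $a\in\R^2$, put $w_a=U_\eps(\cdot+a)-U_\eps$, and suppose that $\|u(t_\kappa)-w_a\|\leq\rho$, so that $\|w_a\|\lesssim\rho$. The profile of $U_\eps$ is a nonzero element of $H^1$, which implies that $\|w_a\|\gtrsim\min(|a|,1)$. Hence $|a|\lesssim\rho$. Since $w_a=a\cdot\nabla U_\eps+O(|a|^2)$ in $\bX^0$, we have $\langle\ell_*,w_a\rangle=O(\rho^2)$. For small $\rho$ it follows that
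$$\|\ell_*\|_*\,\|u(t_\kappa)-w_a\|\geq\tfrac12\rho.$$
Theorem \ref{thm:nonlin} therefore holds with $\rho'=\rho\min\big(1,(2\|\ell_*\|_*)^{-1}\big)$.\qed

\end{document}
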